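\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ii}{\mathrm{i}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Complete asymptotics for the circular $\beta$ ensembles]
{Closed Loop Equations and the Complete Asymptotics of Correlations in the Circular $\beta$ Ensembles}
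\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large $N$ expansion, to all orders, of every correlation function of the Dyson
circular ensemble, for every $\beta>0$. The expansion contains all the oscillatory harmonics, with
explicit gamma function amplitudes, and its coefficients are given by a finite recursion. The
remainder is uniform from macroscopic separations down to the mean spacing. In the bulk limit this
proves the Haldane--Forrester expansion of the $\mathrm{Sine}_\beta$ pair correlation, of which only
the leading term was known for general $\beta$, together with its analogue for any number of points.
The main tool is a linear system of loop equations which closes at each number of points. It also
gives the second resolvent function of Witte and Forrester to all orders, and an exact recursion for
all of its moments.
\end{abstract}

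\subjclass[2020]{60B20, 15B52, 41A60, 82B21}
\maketitle

\section{Introduction}

The Dyson circular $\beta$ ensemble consists of $N$ points $\zeta_1,\dots,\zeta_N$ on the unit circle
$\T$, with probability density proportional to
\begin{equation}\label{pdf}
 \prod_{1\le j<k\le N}|\zeta_j-\zeta_k|^{\beta},\qquad \beta>0 .
\end{equation}
We put $\kappa=\beta/2$ and $\alpha=1/\kappa$. The $m$-point correlation function
$\rho_{(m)}(z_1,\dots,z_m;N)$ is taken with respect to normalised Haar measure, so that $\rho_{(1)}=N$.

Witte and Forrester \cite{WF} derived a hierarchy of loop equations for circular ensembles and applied
it to the second resolvent function of \eqref{pdf},
\begin{equation}\label{W2def}
 W_2(z)=-4\sum_{k\ge1}(m_k+N)z^k,\qquad m_k+N=\E\Big|\sum_j\zeta_j^k\Big|^2,\qquad |z|<1 .
\end{equation}
They computed its expansion through order $N^{-9}$ for $z$ bounded away from $\T$, and found rational
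forms for $m_k$ with $k\le2$. As they explain, their scheme stops short of the circle. The correlation
functions themselves live on $\T$, where terms oscillating like $z^N$ are no longer negligible.

These terms are the subject of an old prediction. Let $\rho^{\rm bulk}_{(m)}$ denote the correlation
functions of the bulk limit, the $\mathrm{Sine}_\beta$ process with unit density. According to Haldane
\cite{Hal} and Forrester \cite{F84}, as $x\to\infty$,
\begin{equation}\label{haldane}
 \rho^{\rm bulk}_{(2)}(x,0)\sim 1-\frac1{\pi^2\beta x^2}+\cdots
 +2\sum_{l\ge1}\frac{d(l)^2}{(2\pi x)^{4l^2/\beta}}\big(\cos 2\pi lx+\cdots\big),
\end{equation}
where the dots stand for series in $1/x$. A replica calculation of Gangardt and Kamenev \cite{GK}
predicts the amplitudes
\begin{equation}\label{amp}
 d(\nu)=\prod_{k=1}^{|\nu|}\frac{\Gamma(1+k\alpha)}{\Gamma(1-(k-1)\alpha)},\qquad \nu\in\Z .
\end{equation}
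For even $\beta$ such asymptotics follow from exact integral formulae \cite[Ch.~13]{F10}. For general
$\beta$, Assiotis \cite{As} recently proved the largest term of $\rho^{\rm bulk}_{(2)}-1$. He singled
out two open problems: the complete expansion, and pointwise asymptotics for $m>2$.

Our main result solves both problems, and does so at finite $N$. For distinct $z_1,\dots,z_m\in\T$ let
\[
 \delta=\min_{i\ne j}|z_i-z_j|,\qquad \Lambda=N\delta,\qquad \omega_{ij}=\frac{z_i}{z_j-z_i}.
\]
For $l$ in the lattice $\cL=\{l\in\Z^m:\sum_i l_i=0\}$ let $|l|^2=\sum_i l_i^2$ and
\begin{equation}\label{El}
 E_l(z;N)=\prod_{i=1}^m d(l_i)\,z_i^{Nl_i}\prod_{i<j}\big(N|z_i-z_j|\big)^{2\alpha l_il_j}.
\end{equation}
We show in Theorem \ref{main} that for all $\beta>0$, $m\ge2$ and $K\ge1$,
\begin{equation}\label{mainexp}
 \frac{\rho_{(m)}(z_1,\dots,z_m;N)}{N(N+\alpha)\cdots(N+(m-1)\alpha)}
 =\sum_{\substack{l\in\cL,\ s\ge0\\ \alpha|l|^2+s<K}}E_l(z;N)\,\frac{R_{l,s}}{N^s}+{\rm O}(\Lambda^{-K}),
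\end{equation}
uniformly in $N$ and $z$ subject only to $\Lambda\ge1$. Here $R_{l,0}=1$, and $R_{l,s}$ is a polynomial
of degree at most $s$ in the $\omega_{ij}$, given by a finite recursion. For $m=2$ the terms with $l=0$
continue the expansion of \cite{WF} to all orders and onto the circle, and those with $l\neq0$ are the
missing oscillations. The bulk limit of \eqref{mainexp} is Corollary \ref{bulk}. The complete form of
\eqref{haldane}, with the amplitudes \eqref{amp}, is Corollary \ref{pair}. We also obtain an exact
recursion for every $m_k$, and the full expansion of $W_2$ with a remainder bound (Propositions
\ref{moments} and \ref{W2}).

The usual loop equations couple $m$ points to $m+1$ points. We work instead with the Blaschke product
of the Killip--Nenciu model, whose moments at $m$ points obey a closed linear system.

The paper is organised as follows. The Blaschke product is introduced in \S\ref{Defs} and its loop
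equations are derived in \S\ref{Loop}. In \S\ref{Scheme} we solve them formally, bound the remainder
and evaluate the amplitudes. We pass to correlation functions in \S\ref{Corr}. The case $m=2$ and the
comparison with $\beta=1,2,4$ occupy \S\ref{Two}, and \S\ref{Survey} relates our results and methods to
earlier work.

\section{Definitions and Estimates for the Random Blaschke Product}\label{Defs}

Constants may depend on $\beta$, $m$ and the order of an expansion or moment, but not on $N$ or $z$
unless we say so. We write $z^n=\prod_iz_i^{n_i}$, $[n]=1+|n|$ and $\|n\|=\frac12\sum_i|n_i|$, and
$(a)_k$ is the rising factorial.

For $\Re a>0$ let $d\sigma_a=\frac a\pi(1-|\gamma|^2)^{a-1}d^2\gamma$ on the unit disc $\D$. It has
total mass one, and $\int|\gamma|^{2k}d\sigma_a=k!/(a+1)_k$. Let $\eta,\gamma_1,\gamma_2,\dots$ be
independent, with $\eta$ uniform on $\T$ and $\gamma_k$ of law $\sigma_{\kappa k}$. Let $\cF_N$ be
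generated by $\eta,\gamma_1,\dots,\gamma_{N-1}$. Define
\begin{equation}\label{Bdef}
 B_1(z)=\eta z,\qquad B_{k+1}(z)=z\,M_{\gamma_k}(B_k(z)),\qquad M_\gamma(b)=\frac{b+\gamma}{1+\bar\gamma b},
\end{equation}
and $L_N=\sum_{k<N}\log(1+\bar\gamma_kB_k)$ on the closed disc. Then $B_N$ is a Blaschke product of
degree $N$, and
\begin{equation}\label{BL}
 B_N(z)=\eta z^Ne^{-2\ii\Im L_N(z)},\qquad z\in\T .
\end{equation}
The Schur parameters of $B_N(z)/z$ are $\gamma_{N-1},\dots,\gamma_1,\eta$, and $e^{L_N}$ is the reversed
Szeg\H{o} polynomial with Verblunsky coefficients $-\eta\bar\gamma_1,\dots,-\eta\bar\gamma_{N-1}$. In
view of Geronimus' theorem \cite{Sim}, two known results take the following form.

\begin{theorem}[Killip--Nenciu \cite{KN}]\label{KN}
We have
\[
 \frac{1+B_N(z)}{1-B_N(z)}=\int\frac{\zeta+z}{\zeta-z}\,d\mu(\zeta),\qquad \mu=\sum_{j=1}^Nw_j\delta_{\zeta_j},
\]
where the $\zeta_j$ have the law \eqref{pdf}, and $(w_1,\dots,w_N)$ is independent of them and has the
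Dirichlet law with all parameters equal to $\kappa$.
\end{theorem}

\begin{theorem}[Chhaibi--Najnudel \cite{CN}]\label{CN}
Almost surely $L_N$ converges locally uniformly in $\D$ to
$L(w)=\sqrt\alpha\sum_{k\ge1}\xi_kw^k/\sqrt k$, where the $\xi_k$ are independent standard complex
Gaussians.
\end{theorem}

The unknowns in our loop equations are
\begin{equation}\label{gdef}
 g_n(N)=g_n(z;N)=\E\prod_{i=1}^mB_N(z_i)^{n_i},\qquad n\in\cL .
\end{equation}
Rotating $\eta$ and all the $\gamma_k$ shows that $e^{\ii t}B_N$ has the law of $B_N$. The same average
therefore vanishes when $\sum_in_i\ne0$.

One step of \eqref{Bdef} is described by the operator
\[
 (\cT_a\phi)(b)=\int\phi(M_\gamma b_1,\dots,M_\gamma b_m)\,d\sigma_a(\gamma).
\]
We say that a matrix $X$ indexed by $\cL$ \emph{represents} the operator
$b^n\mapsto\sum_{n'}X_{nn'}b^{n'}$. Let $T(a)$ represent $\cT_a$, and put $Z={\rm diag}(z^n)$ and
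$\mathsf n_i={\rm diag}(n_i)$. The function $\cT_ab^n$ is holomorphic and bounded by one when $|b_i|<1$
for $n_i>0$ and $|b_i|>1$ for $n_i<0$. Its Laurent coefficients there are the $T_{nn'}(a)$.

\begin{lemma}\label{Texp}
There are matrices $T_s$ such that for $b\in\T^m$, $N\ge1$ and every $K$,
\begin{equation}\label{Tasym}
 \cT_{\kappa N}b^n=\sum_{s\le K}N^{-s}\sum_{n'}(T_s)_{nn'}b^{n'}+{\rm O}\big([n]^{2K+2}N^{-K-1}\big).
\end{equation}
The entry $(T_s)_{nn'}$ vanishes if $\|n-n'\|>s$, and for fixed $n-n'$ it is a polynomial in $n$ and
$\alpha$. Moreover $T_0=I$ and $(T_1)_{nn}=-\alpha|n|^2$. For fixed $n$ and large $N$ the remainder is
${\rm O}(N^{-K-1})$ in $C^m(\T^m)$, locally uniformly in $\Re\kappa>0$.
\end{lemma}

\begin{proof}
The integrand is $b^n\prod_i(1+\gamma/b_i)^{n_i}(1+\bar\gamma b_i)^{-n_i}$. As a function of independent
variables $\gamma,\bar\gamma$ it is bounded on the polydisc of radius $1/(2[n])$, and its actual modulus
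is one. Its Taylor remainder of order $2K+2$ is therefore ${\rm O}(([n]|\gamma|)^{2K+2})$ throughout $\D$.
Only the terms $|\gamma|^{2k}$ survive integration. They shift $n$ by at most $k$ in the norm $\|\cdot\|$,
and the coefficient of $|\gamma|^2$ is $-b^n\sum_{i,j}n_in_jb_j/b_i$. Expanding $k!/(\kappa N+1)_k$ in
powers of $1/N$ gives \eqref{Tasym}. For the last assertion, the Taylor remainder has $C^m$ norm
${\rm O}(|\gamma|^{2K+2}(1-|\gamma|)^{-m})$, which we integrate against $|d\sigma_{\kappa N}|$.
\end{proof}

\begin{lemma}\label{neg}
For $w\in\D$ we have $\E(1-|B_N(w)|^2)\le N(1-|w|^2)$. If $|w|=e^{-t/N}$ with $0<t\le1$, then for all
$p,\nu\ge1$
\begin{equation}\label{negmom}
 \E(1-|B_N(w)|^2)^{-p}\le C_pt^{-p},\qquad \E|B_N(w)|^\nu\le C_p(\nu t)^{-p}.
\end{equation}
All moments of
\[
 \cX(z)=\frac1N\sum_{j=1}^N\frac{\zeta_j+e^{-1/N}z}{\zeta_j-e^{-1/N}z},\qquad z\in\T,
\]
are bounded uniformly in $N$.
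\end{lemma}

\begin{proof}
Put $r=|w|$, $y_k=1-|B_k(w)|^2$ and $V_k=(1-|\gamma_k|^2)/|1+\bar\gamma_kB_k(w)|^2$. Then
\[
 y_1=1-r^2,\qquad y_{k+1}=1-r^2+r^2V_ky_k .
\]
Averaging over the phase of $\gamma_k$ gives $\E[V_k|\cF_k]\le1$, and hence the first claim. It also gives,
for $\kappa k\ge p+1$,
\[
 \E[V_k^{-p}|\cF_k]\le\E\frac{1+C_p|\gamma_k|^2}{(1-|\gamma_k|^2)^p}\le1+\frac{C_p'}k .
\]
Now $y_N\ge(1-r^2)r^N\sum_{N/2\le k\le N}V_k\cdots V_{N-1}$. For large $N$ each product here has a
bounded moment of order $-p$, so convexity of $x^{-p}$ gives the first bound in \eqref{negmom}. For
bounded $N$ we use $y_N\ge1-r^2$. The second bound follows from $|B_N|^\nu\le e^{-\nu y_N/2}$. Finally, by
Theorem \ref{KN}, $\cX(z)$ is the conditional expectation, given the $\zeta_j$, of $(1+B_N)/(1-B_N)$ at
$e^{-1/N}z$.
\end{proof}

Note that $\Re\cX(z)$ is comparable to $\sum_j(1+N|\zeta_j-z|)^{-2}$. In particular the number of points
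in an arc of length $1/N$ has bounded moments.

\section{Closed Loop Equations for general \texorpdfstring{$N$ and $\beta$}{N and beta}}\label{Loop}

Let $D_i=z_i\partial/\partial z_i$, let $e_i$ be the coordinate vectors, and define matrices $H_i$ by
\begin{equation}\label{Hdef}
 (H_ig)_n=\sum_{j\ne i}n_in_j\big[(1+\omega_{ij})g_{n+e_i-e_j}+\omega_{ij}\,g_{n-e_i+e_j}-(1+2\omega_{ij})g_n\big].
\end{equation}
Put $\nabla_i^{N}=D_i-N\mathsf n_i-\alpha H_i$. These operators are compatible with the step from $N$ to
$N+1$.

\begin{lemma}\label{inter}
For $1\le i\le m$ we have $\nabla_i^{N+1}\,Z\,T(\kappa N)=Z\,T(\kappa N)\,\nabla_i^{N}$.
\end{lemma}

\begin{proof}
With $a=\kappa N$ and $\tilde H_i=Z^{-1}H_iZ$, the claim reads
\begin{equation}\label{inter2}
 T(a)(a\mathsf n_i+H_i)=(a\mathsf n_i+\tilde H_i)T(a).
\end{equation}
The matrices $\mathsf n_i$, $H_i$, $\tilde H_i$ represent the operators $b_i\partial_{b_i}$,
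$-\sum_{j\ne i}h_{ij}\partial_{b_i}\partial_{b_j}$, $-\sum_{j\ne i}\tilde h_{ij}\partial_{b_i}\partial_{b_j}$,
where
\[
 h_{ij}(b)=\frac{(b_i-b_j)(z_jb_i-z_ib_j)}{z_i-z_j},\qquad
 \tilde h_{ij}(b)=\frac{(b_i-b_j)(z_ib_i-z_jb_j)}{z_i-z_j}.
\]
Fix $n$, and take $|b_j|<1$ if $n_j\ge0$ and $|b_j|>1$ otherwise. Write $f_j=M_\gamma(b_j)$,
$f_j'=M_\gamma'(b_j)$ and
\[
 \{u,v\}=(1-|\gamma|^2)(\partial_\gamma u\,\partial_{\bar\gamma}v-\partial_{\bar\gamma}u\,\partial_\gamma v),
 \qquad \tau=\frac{1-|\gamma|^2}{(1+\bar\gamma b_i)(1+\bar\gamma b_j)} .
\]
Direct calculation gives $f_i-f_j=\tau(b_i-b_j)$, $f_i'f_j'=\tau^2$ and
$\{f_i,f_j\}=\tau(b_if_i-b_jf_j)$. Therefore
\begin{align*}
 \tilde h_{ij}(f)-h_{ij}(b)f_i'f_j'
 &=\tau\,\frac{(b_i-b_j)(z_if_i-z_jf_j)-(f_i-f_j)(z_jb_i-z_ib_j)}{z_i-z_j}\\
 &=\{f_i,f_j\}.
\end{align*}
We also have $f_i-b_if_i'=(\gamma\partial_\gamma-\bar\gamma\partial_{\bar\gamma})f_i$.

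Let $u=f_i^{n_i}$ and $v=\prod_{j\ne i}f_j^{n_j}$. By our choice of $b$, both are smooth on $|\gamma|\le1$.
By the last two identities, row $n$ of the difference of the two sides of \eqref{inter2} consists of the
Laurent coefficients in $b$ of
\[
 \int\big(\{u,v\}-av(\gamma\partial_\gamma-\bar\gamma\partial_{\bar\gamma})u\big)\,d\sigma_a .
\]
This equals
\[
 \frac a\pi\int_\D\Big(\partial_{\bar\gamma}\big[(1-|\gamma|^2)^av\,\partial_\gamma u\big]
 -\partial_\gamma\big[(1-|\gamma|^2)^av\,\partial_{\bar\gamma}u\big]\Big)d^2\gamma,
\]
which vanishes by Stokes' theorem.
\end{proof}

\begin{proposition}\label{loop}
Let $z_1,\dots,z_m$ be distinct, non-zero and off $\T$. Let $n\in\cL$ have $n_j\ge0$ when $|z_j|<1$ and
$n_j\le0$ when $|z_j|>1$. Then
\begin{equation}\label{LE}
 D_ig_n=Nn_ig_n+\alpha(H_ig)_n,\qquad 1\le i\le m .
\end{equation}
\end{proposition}

\begin{proof}
The matrices $H_i$ and $T(a)$ preserve the sign conditions on $n$. For $N=1$ we have $g_n=z^n$ and
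$H_ig=0$. By \eqref{Bdef}, $g(N+1)=ZT(\kappa N)g(N)$. The series converge geometrically, because
$|T_{nn'}|\le1$ and $|g_{n'}|\le|z^{n'}|$ by Schwarz's lemma. Lemma \ref{inter} completes the induction.
\end{proof}

\section{Large \texorpdfstring{$N$}{N} Solution of the Loop Equations on the Unit Circle}\label{Scheme}

In this section $z_1,\dots,z_m$ are distinct points of $\T$, so that $|g_n|\le1$.

\subsection{The formal solution}
Call a formal matrix series $X(N)=\sum_{s\ge0}N^{-s}X_s$ \emph{admissible} if $(X_s)_{nl}$ vanishes for
$\|n-l\|>s$ and, for fixed $n-l$, is a polynomial in $l$, $\alpha$ and the $\omega_{ij}$, of degree at
most $s$ in the $\omega_{ij}$. Since $|\omega_{ij}|\le1/\delta$ and $\delta\le2$, this implies
\begin{equation}\label{adm}
 |(X_s)_{nl}|\le C_s[l]^{c_s}\delta^{-s}.
\end{equation}
Admissible series are closed under products, and under inversion when $X_0=I$. Two examples are
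$\hat T(N)=\sum_sN^{-s}T_s$ and $\Theta(N)={\rm diag}\big((1+1/N)^{-\alpha|l|^2}\big)$.

\begin{proposition}\label{formal}
There is a unique admissible series $Q$ with $Q_0=I$ and
\begin{equation}\label{Qeq}
 Q(N+1)\,Z\,\Theta(N)=Z\,\hat T(N)\,Q(N).
\end{equation}
Its columns $q_s(n)=(Q_s)_{nl}$ satisfy, for every $i$,
\begin{equation}\label{rec}
 (n_i-l_i)\,q_{s+1}(n)=\big(D_i+\alpha(H_i)_{ll}\big)q_s(n)-\alpha(H_iq_s)(n).
\end{equation}
The entries with $n\ne l$ are computed from \eqref{rec}, and $q_s(l)$ from the coefficient of $N^{-s-1}$
in the $(l,l)$ entry of \eqref{Qeq}.
\end{proposition}

\begin{proof}
Column $l$ of \eqref{Qeq} is the equation
\begin{equation}\label{col}
 z^l(1+1/N)^{-\alpha|l|^2}q(N+1)=Z\hat T(N)q(N),\qquad q(N)=\sum_{s\ge0}N^{-s}q_s .
\end{equation}
We first solve it over the field of rational functions of $z$. In a row $n\ne l$, the coefficient of
$N^{-s}$ expresses $(z^l-z^n)q_s(n)$ through $q_0,\dots,q_{s-1}$. In particular $q_0(n)=0$. In row $l$
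the coefficient of $N^0$ is trivial. Since $(T_1)_{ll}=-\alpha|l|^2$, the coefficient of $N^{-s-1}$ reads
\begin{equation}\label{diag}
 s\,q_s(l)=-\sum_{n\ne l}(T_1)_{ln}q_s(n)+(\text{a linear form in }q_0,\dots,q_{s-1}),
\end{equation}
with coefficients polynomial in $l,\alpha$ and independent of $z$. For $s=0$ this holds automatically.
So \eqref{col} has exactly one solution for each value of $q_0(l)$, and by induction $q_s(n)=0$ for
$\|n-l\|>s$. We take $q_0(l)=1$.

It remains to see that the denominators $z^l-z^n$ cancel. Set
\[
 \tilde q(N)=\big(\nabla_i^N+Nl_i+\alpha(H_i)_{ll}\big)q(N).
\]
This series has no positive power of $N$, because $(l_i-\mathsf n_i)q_0=0$. Each entry of \eqref{inter2}
involves only finitely many entries of $T$, so Lemma \ref{inter} also holds for the series $\hat T$.
Applying $\nabla_i^{N+1}+Nl_i+\alpha(H_i)_{ll}$ to \eqref{col} now shows that $\tilde q$ solves
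\eqref{col}. But $\tilde q_0(l)=0$, so $\tilde q=0$. This is \eqref{rec}.

For $n\ne l$ choose $i$ with $n_i\ne l_i$. As
$D_i\omega_{ij}=-D_j\omega_{ij}=\omega_{ij}(1+\omega_{ij})$, the recursion \eqref{rec} raises the degree
in the $\omega_{ij}$ by at most one, and \eqref{diag} does not raise it. Admissibility follows by
induction on $s$.
\end{proof}

The coefficients in \eqref{mainexp} are the column sums
\begin{equation}\label{Rdef}
 R_{l,s}=\sum_{\|n-l\|\le s}(Q_s)_{nl}.
\end{equation}

\subsection{The remainder}
Let $P=Q^{-1}$. For an integer $K\ge1$ put
\[
 u^K(N)=\sum_{s\le K}N^{-s}P_s\,g(N).
\]

\begin{lemma}\label{modes}
There are functions $A_l(z)$, independent of $K$ and $N$, such that for each fixed $l$ and all
$\Lambda\ge1$,
\begin{equation}\label{low}
 u^K_l(N)=A_l(z)\,z^{Nl}N^{-\alpha|l|^2}+{\rm O}(\Lambda^{-K}).
\end{equation}
There is also $c=c(K)$ such that $u^K_l(N)={\rm O}([l]^c\Lambda^{-K})$ uniformly over all $l$ with
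$\alpha|l|^2\ge K+1$.
\end{lemma}

\begin{proof}
By \eqref{Bdef} and Lemma \ref{Texp},
\begin{equation}\label{gstep}
 g_n(N+1)=z^n\sum_{s\le K}N^{-s}(T_sg(N))_n+{\rm O}([n]^{2K+2}N^{-K-1}).
\end{equation}
Insert this in $u^K(N+1)-Z\Theta(N)u^K(N)$, and expand the powers of $N+1$ and $\Theta(N)$ through order
$N^{-K}$. By \eqref{Qeq} we have $P(N+1)Z\hat T(N)=Z\Theta(N)P(N)$, so the terms of orders
$N^0,\dots,N^{-K}$ cancel. Each remaining term carries a factor ${\rm O}(N^{-K-1})$ and a single $P_s$ with
$s\le K$. Thus, by \eqref{adm}, the quantity $v(N)=z^{-Nl}N^{\alpha|l|^2}u^K_l(N)$ satisfies
\begin{equation}\label{incr}
 |v(N+1)-v(N)|\le C[l]^c\,\delta^{-K}(N+1)^{\alpha|l|^2-K-1},\qquad N\ge1 .
\end{equation}
We also have $|v(1)|\le C[l]^c\delta^{-K}$. If $\alpha|l|^2\ge K+1$, summing from $1$ to $N-1$ gives the
second claim.

If $K>\alpha|l|^2$, then $v(N)$ has a limit $A_l(z)$, and summing from $N$ to $\infty$ gives \eqref{low}.
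For $K'>K$ we have $u^{K'}_l-u^K_l={\rm O}(\Lambda^{-K-1})$. Hence the limit does not depend on the choice
of $K>\alpha|l|^2$, and \eqref{low} holds for the smaller values of $K$ as well.
\end{proof}

\subsection{The amplitudes}
We show that $A_l$ is analytic in $\kappa$ and then evaluate it for large $\kappa$.

\begin{lemma}\label{analytic}
For fixed $l$ and $z$, the amplitude $A_l(z)$ is real analytic in $\kappa>0$.
\end{lemma}

\begin{proof}
Let $\kappa$ range over a compact subset of the sector $|\arg\kappa|<\pi/6$. Averages of functions of
$B_N$ are defined by integration against the complex measures $\sigma_{\kappa k}$, and are holomorphic in
$\kappa$. Let $\mathcal W$ be the space of functions in the Sobolev space $W^{m,2}(\T^m)$ that are
invariant under $b\mapsto e^{\ii t}b$. We claim that
\begin{equation}\label{poly}
 \big|\E\,\phi(B_N(z_1),\dots,B_N(z_m))\big|\le CN^{c_0}\|\phi\|_{\mathcal W},\qquad\phi\in\mathcal W .
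\end{equation}
Given this, the last assertion of Lemma \ref{Texp} lets us repeat the proof of \eqref{incr}. We obtain
$v(N+1)-v(N)={\rm O}(N^{|l|^2\Re\alpha+c_0-K-1})$, where $c_0$ does not depend on $K$. For large $K$ the
holomorphic functions $v(N)$ then converge uniformly, which proves the lemma.

Passing from $B_{k+1}$ to $B_k$ in \eqref{poly} applies to $\phi$ an isometric translation followed by
$\cT_{\kappa k}$. Any fixed number of these steps is bounded in the supremum norm, which is controlled by
the norm of $\mathcal W$. So \eqref{poly} follows once we show that
\begin{equation}\label{Tnorm}
 \|\cT_a\phi\|_{\mathcal W}\le e^{C/|a|}\|\phi\|_{\mathcal W}\qquad\text{for $|a|$ large and $|\arg a|<\pi/6$.}
\end{equation}
We may take $\phi$ smooth.

Let $X,Y,J$ be the real vector fields on $\T^m$ that generate the diagonal actions of $M_{\tanh t}$,
$M_{\ii\tanh t}$ and $b\mapsto e^{2\ii t}b$. The Casimir operator $\Omega=\frac14(X^2+Y^2-J^2)$ commutes
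with every $M_\gamma$, and hence with $\cT_a$. Since $J\phi=0$, we have
$\Omega\phi(b)=\partial_\epsilon\partial_{\bar\epsilon}\phi(M_\epsilon b)|_{\epsilon=0}$. Now
$M_\epsilon\circ M_\gamma$ is $M_{M_\gamma(\epsilon)}$ followed by a rotation, so
\[
 (\Omega\phi)(M_\gamma b)=(1-|\gamma|^2)^2\partial_\gamma\partial_{\bar\gamma}\big[\phi(M_\gamma b)\big].
\]
We integrate against $\sigma_a$, integrate by parts, and use
\[
 \partial_\gamma\partial_{\bar\gamma}(1-|\gamma|^2)^{a+1}=a(a+1)(1-|\gamma|^2)^{a-1}-(a+1)^2(1-|\gamma|^2)^a .
\]
The result is
\begin{equation}\label{berezin}
 \cT_{a+1}\phi=\Big(1-\frac{\Omega}{a(a+1)}\Big)\cT_a\phi .
\end{equation}
For large $|a|$ the function $y=\cT_a\phi$ lies in $C^{m+2}$, and $Jy=0$. A smooth real vector field is
skew-adjoint on $W^{m,2}$ up to a bounded operator. In that space, therefore,
\[
 \langle X^2y,y\rangle=-\|Xy\|^2+{\rm O}(\|Xy\|\,\|y\|),
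\]
and likewise for $Y$. As $|\arg a(a+1)|<\pi/3$, it follows that
\[
 \Re\Big\langle-\frac{\Omega y}{a(a+1)},y\Big\rangle\ge-\frac{C}{|a|^2}\|y\|^2 .
\]
So \eqref{berezin} gives $\|\cT_{a+1}\phi\|\ge(1-C|a|^{-2})\|\cT_a\phi\|$. Iterate this inequality. Since
$\cT_{a+k}\phi\to\phi$ in $C^m$ as $k\to\infty$, and $\sum_{k\ge0}|a+k|^{-2}={\rm O}(1/|a|)$, we obtain
\eqref{Tnorm}.
\end{proof}

\begin{proposition}\label{amplitude}
For every $\kappa>0$,
\[
 A_l(z)=\prod_id(l_i)\prod_{i<j}|z_i-z_j|^{2\alpha l_il_j}.
\]
\end{proposition}

\begin{proof}
Fix $l$. By Lemma \ref{analytic} we may take $\alpha$ as small as we please. For
$\nu\in\{\pm l_1,\dots,\pm l_m\}$ write $U^\nu_N=e^{-2\ii\nu\Im L_N}$ and $U^\nu=e^{-2\ii\nu\Im L}$.
Integrals over $\T$ are with respect to Haar measure.

\emph{The Gaussian limit.} By Theorem \ref{CN}, for points $w_i\in\D$,
\begin{equation}\label{gauss}
 \E\prod_i\frac{U^{\nu_i}(w_i)}{(1-|w_i|^2)^{\alpha\nu_i^2}}=\prod_{i<j}|1-w_i\bar w_j|^{2\alpha\nu_i\nu_j}.
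\end{equation}
Since $|1-r_ir_jz_i\bar z_j|\ge|z_i-z_j|/2$, dominated convergence applies to the right side when $\alpha$
is small. Expanding the $2m$-th absolute moment of a difference, we find that for continuous $f$ the limit
\[
 I^\nu(f)=\lim_{r\to1}(1-r^2)^{-\alpha\nu^2}\int_\T f(z)U^\nu(rz)
\]
exists in $L^{2m}$, and that
\begin{equation}\label{Imom}
 \E\prod_{i=1}^mI^{l_i}(f_i)=\int_{\T^m}\prod_if_i(z_i)\prod_{i<j}|z_i-z_j|^{2\alpha l_il_j}.
\end{equation}

\emph{One point.} For $z\in\T$ and given $\cF_k$, the variable $\bar\gamma_kB_k(z)$ has law
$\sigma_{\kappa k}$. By the Chu--Vandermonde sum,
\[
 \int\Big(\frac{1+\gamma}{1+\bar\gamma}\Big)^{\nu}d\sigma_a={}_2F_1(-\nu,\nu;a+1;1)
 =\frac{(a+1-|\nu|)_{|\nu|}}{(a+1)_{|\nu|}} .
\]
Hence
\begin{equation}\label{dN}
 d_N(\nu):=\E\,U^\nu_N(z)=\prod_{j=1}^{|\nu|}\prod_{k=1}^{N-1}\frac{k-(j-1)\alpha}{k+j\alpha}
 \sim d(\nu)N^{-\alpha\nu^2},
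\end{equation}
and $d_N(\nu)>0$ for small $\alpha$.

\emph{Conditioning.} We claim that
\begin{equation}\label{cond}
 \E[I^\nu(f)|\cF_N]=\frac1{d_N(\nu)}\int_\T f\,U^\nu_N .
\end{equation}
Fix $w=rz$ and $N'>N$, and regard $e^{L_{N'}(w)-L_N(w)}$ as a function of $b=B_N(w)$ and
$\gamma_N,\dots,\gamma_{N'-1}$. By \eqref{Bdef}, the vector $(1+\bar\gamma_kB_k)(B_{k+1},1)$ is linear in
$(B_k,1)$. So this function is affine in $b$. It has no zero for $|b|\le1$, and thus equals $G(1+bF)$ with
$|F|<1$, where $(G,F)$ is independent of $\cF_N$. Rotating $\gamma_N,\dots,\gamma_{N'-1}$ by a common angle
fixes $G$ and rotates $F$. Consequently
\[
 h(b)=\E\big[(\bar G/G)^\nu e^{-2\ii\nu\arg(1+bF)}\big]
\]
depends only on $|b|$. By orthogonality of the powers of $F$,
\[
 |h(b)-h(1)|\le2|\nu|\Big(\sum_{k\ge1}\frac{(1-|b|^k)^2}{k^2}\Big)^{1/2}\le C(1-|b|)^{1/2}.
\]
We have $\E[U^\nu_{N'}(w)|\cF_N]=U^\nu_N(w)h(B_N(w))$. Let $N'\to\infty$ along a subsequence on which $h(1)$
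converges, say to $h_w$. The first bound of Lemma \ref{neg} gives
\[
 \big\|\E[U^\nu(w)|\cF_N]-h_wU^\nu_N(w)\big\|_{L^2}\le C\big(N(1-r)\big)^{1/2}.
\]
For $\alpha\nu^2<\frac12$ and fixed $N$, this error is ${\rm o}((1-r)^{\alpha\nu^2})$. Take expectations,
and recall that $L_N$ is continuous on the closed disc. By \eqref{gauss} and \eqref{dN},
$h_w(1-r^2)^{-\alpha\nu^2}\to1/d_N(\nu)$ as $r\to1$, uniformly in $z$. This proves \eqref{cond}.

\emph{Conclusion.} By martingale convergence, \eqref{cond} tends to $I^\nu(f)$ in $L^{2m}$ as $N\to\infty$.
By \eqref{BL}, $\E\prod_iU_N^{l_i}(z_i)=z^{-Nl}g_l(z;N)$. Therefore
\[
 \int_{\T^m}\prod_i\frac{f_i(z_i)}{d_N(l_i)}\;z^{-Nl}g_l(z;N)
\]
converges to \eqref{Imom}. On the other hand, if $\alpha|l|^2<1$, then \eqref{low} with $K=1$ shows that
$N^{\alpha|l|^2}z^{-Nl}g_l\to A_l$ locally uniformly off the diagonals. Taking the $f_i$ with disjoint
supports and using \eqref{dN} identifies $A_l$.
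\end{proof}

Since $\sum_{i<j}2l_il_j=-|l|^2$, the main term of \eqref{low} is exactly $E_l(z;N)$. It obeys
\begin{equation}\label{Ebound}
 |E_l(z;N)|\le C_l\Lambda^{-\alpha|l|^2}.
\end{equation}
Indeed, for $r=1-\delta/4$ the Fourier series of the logarithm gives
$\sum_{i,j}l_il_j\log|1-rz_i\bar z_j|\le0$. The diagonal terms sum to $|l|^2\log(\delta/4)$, while
$|1-rz_i\bar z_j|/|z_i-z_j|\in[\frac34,\frac54]$ for $i\ne j$.

\begin{proposition}\label{gexp}
For each $K$ there is $c\ge0$ such that, uniformly in $n\in\cL$ and $\Lambda\ge1$,
\[
 g_n(z;N)=\sum_{\alpha|l|^2+s<K}E_l(z;N)\frac{(Q_s)_{nl}}{N^s}+{\rm O}\big([n]^c\Lambda^{-K}\big).
\]
\end{proposition}

\begin{proof}
From $QP=I$ and \eqref{adm} we get
$g_n=\sum_{s\le K}N^{-s}(Q_su^K)_n+{\rm O}([n]^c\Lambda^{-K-1})$. Insert Lemma \ref{modes}, using
\eqref{low} for the finitely many $l$ with $\alpha|l|^2<K+1$. By \eqref{adm} and \eqref{Ebound}, the terms
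with $\alpha|l|^2+s\ge K$ are absorbed in the error.
\end{proof}

\section{Large \texorpdfstring{$N$}{N} Expansion of the Correlation Functions and the Bulk Limit}\label{Corr}

Formally, the left side of \eqref{mainexp} is $\sum_ng_n$. The errors in Proposition \ref{gexp} are not
summable, so we first smooth on a scale slightly below $1/N$. The next lemma shows that this does no harm.
Write $z_i=e^{\ii\theta_i}$ and $\zeta_j=e^{\ii\vartheta_j}$.

\begin{lemma}\label{smooth}
For $\Lambda\ge1$ and every $p\ge0$, all $\theta$-derivatives of $\rho_{(m)}$ of order $p$ are
${\rm O}(N^{m+p})$.
\end{lemma}

\begin{proof}
Let $\chi$ be smooth and even, equal to $1$ on $[-\frac18,\frac18]$ and supported in $[-\frac14,\frac14]$.
The functions $v_i(x)=N^{-1}\chi(N(x-\theta_i))$, extended periodically, have disjoint supports. Put
$\cV_i=\sum_jv_i(\vartheta_j)\partial/\partial\vartheta_j$. Changing variables in \eqref{pdf} along the
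flow of $\cV_i$ gives $\E[\cV_iF]=-\E[\Sigma_iF]$ for smooth $F$, where
\[
 \Sigma_i=\sum_jv_i'(\vartheta_j)+\kappa\sum_{j<k}\big(v_i(\vartheta_j)-v_i(\vartheta_k)\big)\cot\frac{\vartheta_j-\vartheta_k}2
\]
is itself smooth. We claim that
\begin{equation}\label{score}
 |\cV_{i_1}\cdots\cV_{i_p}\Sigma_i|\le C_p\big(1+|\cX(z_i)|\big)^2 .
\end{equation}
The single sum contributes ${\rm O}(1)$ for each point in the support of $v_i$. In the double sum a pair
of angles $x,y$ contributes only if one of them, say $x$, is in that support. If $y$ is within $1/(2N)$ of
$\theta_i$, the contribution is ${\rm O}(1)$ by scaling. Otherwise it is
\[
 \frac{\psi(x)}N\cot\frac{x-y}2+{\rm O}\big((N|e^{\ii y}-z_i|)^{-2}\big),
\]
with $\psi$ bounded and independent of $y$. The error collects the terms in which the cotangent is
differentiated. Within the same error we may replace the cotangent by
$\Im\frac{e^{\ii y}+w}{e^{\ii y}-w}$, where $w=e^{-1/N}z_i$. The sum over $y$ is thus
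${\rm O}(|\cX(z_i)|)$, and the number of points $x$ is ${\rm O}(\Re\cX(z_i))$. This proves \eqref{score}.

Let $f$ be smooth and supported in the cube of half-side $1/(8N)$ about $\theta$, and let
$F_f=\sum f(\vartheta_{j_1},\dots,\vartheta_{j_m})$. Then $\cV_iF_f=N^{-1}F_{\partial_if}$. Integrating by
parts $p$ times, and using \eqref{score} and Lemma \ref{neg}, we find
\[
 \Big|\int\rho_{(m)}\,\partial_{i_1}\cdots\partial_{i_p}f\Big|\le C_pN^p\|f\|_\infty .
\]
So, in the variables $N\theta_i$, every distributional derivative of $N^{-m}\rho_{(m)}$ is a measure of
bounded mass on a cube of fixed size. The Sobolev embedding theorem finishes the proof.
\end{proof}

\begin{theorem}\label{main}
Let $\beta>0$, and let $m\ge2$ and $K\ge1$ be integers. Define $E_l$ by \eqref{amp} and \eqref{El}, and
$R_{l,s}$ by \eqref{Rdef}. There is a constant $C=C(\beta,m,K)$ such that
\[
 \bigg|\frac{\rho_{(m)}(z_1,\dots,z_m;N)}{\prod_{k=0}^{m-1}(N+k\alpha)}
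 -\sum_{\alpha|l|^2+s<K}E_l(z;N)\frac{R_{l,s}}{N^s}\bigg|\le C\Lambda^{-K}
\]
for all $N$ and all $z\in\T^m$ with $\Lambda=N\min_{i\ne j}|z_i-z_j|\ge1$. The term with indices $(l,s)$ is
${\rm O}(\Lambda^{-\alpha|l|^2-s})$.
\end{theorem}

\begin{proof}
The last statement follows from \eqref{adm} and \eqref{Ebound}. By Lemma \ref{smooth} we may then assume
that $\Lambda$ is large. With $c$ as in Proposition \ref{gexp}, put $\epsilon=1/(2c+2m)$ and
$M=N\Lambda^\epsilon$.

Let $\cS$ be the Fourier multiplier $\prod_i\chi(k_i/M)$, in one or in $m$ variables. On periodic
functions of $m$ angles it is convolution over $\R^m$ with $M^m\varphi(M\,\cdot)$, where $\varphi$ is a
Schwartz function with integral one and vanishing higher moments. Let $\mathcal U$ be the cube of
half-side $\delta/8$ about $\theta$, on which the minimal separation is at least $\delta/2$. Let
$\cS_{\mathcal U}F$ be the part of the convolution $\cS F(\theta)$ that comes from $\mathcal U$. The decay of
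$\varphi$ and Taylor's theorem give, for every $p$:
\begin{enumerate}
\item[(i)] if $F$ is a measure with variation ${\rm O}(N^{-m})$ on each cube of side $1/N$, for instance a
bounded function, then $\cS F(\theta)=\cS_{\mathcal U}F+{\rm O}(\Lambda^{-p})$;
\item[(ii)] if the derivatives of $F$ of each order $k$ are ${\rm O}(N^k)$ on $\mathcal U$, then
$\cS_{\mathcal U}F=F(\theta)+{\rm O}(\Lambda^{-p})$.
\end{enumerate}

Consider $\varrho=\E\,\mu^{\otimes m}$, with $\mu$ from Theorem \ref{KN}. Since
$\E\,w_1\cdots w_m=\kappa^m/(\kappa N)_m$, its density off the diagonals is
$\rho_{(m)}/\prod_{k<m}(N+k\alpha)$. If an arc $I$ contains $N_I$ points, then
$\E\,\mu(I)^m=\E(\kappa N_I)_m/(\kappa N)_m$. By Lemma \ref{neg} and H\"older's inequality, (i) applies to
$\varrho$. By Lemma \ref{smooth}, so does (ii). Hence
\begin{equation}\label{S1}
 \frac{\rho_{(m)}(z;N)}{\prod_{k<m}(N+k\alpha)}=\cS\varrho(\theta)+{\rm O}(\Lambda^{-p}).
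\end{equation}
Theorem \ref{KN} says that
\begin{equation}\label{muhat}
 \sum_{k\ge1}z^k\int\zeta^{-k}d\mu=\sum_{\nu\ge1}B_N(z)^\nu .
\end{equation}
Thus $\cS\mu=\sum_{\nu\in\Z}\cS(B_N^\nu)$, and the sum is finite because $B_N(0)=0$. It follows that
\begin{equation}\label{S2}
 \cS\varrho=\sum_{n\in\cL}\cS g_n .
\end{equation}

For $\nu\ge1$, the function $\cS(B_N^\nu)$ is obtained from $B_N(e^{-1/M}\,\cdot)^\nu$ by the multiplier
$e^{k/M}\chi(k/M)$, whose kernel has bounded $L^1$ norm. Negative $\nu$ are handled by conjugation. We use
this in a coordinate where $|n_i|$ is largest, and bound the other factors by constants. By
\eqref{negmom} with $t=\Lambda^{-\epsilon}$,
\[
 |\cS g_n|\le C_p(\Lambda^\epsilon/|n|)^p .
\]
So the terms of \eqref{S2} with $|n|>\Lambda^{2\epsilon}$ contribute less than any power of $\Lambda^{-1}$.

For $|n|\le\Lambda^{2\epsilon}$ we replace $\cS$ by $\cS_{\mathcal U}$ using (i), and insert Proposition
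\ref{gexp}. The errors add up to ${\rm O}(\Lambda^{2\epsilon(c+m)-K})={\rm O}(\Lambda^{1-K})$. The main terms
involve only a fixed finite set of $n$, and they add up to
\[
 \cS_{\mathcal U}\sum_{\alpha|l|^2+s<K}E_lR_{l,s}N^{-s},
\]
to which (ii) applies. With \eqref{S1} this proves the expansion with error ${\rm O}(\Lambda^{1-K})$.
Finally, replace $K$ by $K+1$ and absorb the terms with $\alpha|l|^2+s\ge K$ in the error.
\end{proof}

Now put $z_i=e^{2\pi\ii x_i/N}$ and let $N\to\infty$. Then $\omega_{ij}/N\to\ii/(2\pi(x_i-x_j))$. So
$N^{-s}R_{l,s}$ tends to a homogeneous polynomial $R^{\rm bulk}_{l,s}(x)$ of degree $s$ in the
$1/(x_i-x_j)$.

\begin{corollary}\label{bulk}
For all $\beta>0$, $m\ge2$ and $K\ge1$, uniformly for $\Delta=\min_{i\ne j}|x_i-x_j|\ge1$,
\[
 \rho^{\rm bulk}_{(m)}(x)=\sum_{\alpha|l|^2+s<K}R^{\rm bulk}_{l,s}(x)\prod_id(l_i)e^{2\pi\ii l_ix_i}
 \prod_{i<j}|2\pi(x_i-x_j)|^{2\alpha l_il_j}+{\rm O}(\Delta^{-K}).
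\]
\end{corollary}

\begin{proof}
The points $N\vartheta_j/2\pi$ converge in law to $\mathrm{Sine}_\beta$ \cite{KS}. Their counts in bounded
intervals have bounded moments by Lemma \ref{neg}, so the correlation measures converge too. By Lemma
\ref{smooth}, $N^{-m}\rho_{(m)}$ converges locally uniformly on $\Delta>\frac12$ to the continuous version
of $\rho^{\rm bulk}_{(m)}$. As $\Lambda\to2\pi\Delta$, we may pass to the limit in Theorem \ref{main}.
\end{proof}

\begin{remark}
By \eqref{amp}, no amplitude vanishes when $\kappa$ is irrational. If $\kappa=p/q$ in lowest terms, the
harmonic $l$ is present exactly when $\max_i|l_i|\le p$.
\end{remark}

\section{The Two-Point Function and the Exactly Soluble Cases}\label{Two}

Take $m=2$ and write $n$ for $(n,-n)$. By rotation invariance $g_n$ depends only on $z=z_1/z_2$. With
$\omega=z/(1-z)$ and $D=z\,d/dz$, the loop equations \eqref{LE} for $|z|<1$ become
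\begin{equation}\label{LE2}
 g_0=1,\qquad g_n=N^{-1}(\mathcal Rg)_n\quad(n\ge1),
\end{equation}
where $(\mathcal Rg)_0=0$ and
\[
 (\mathcal Rg)_n=\frac{Dg_n}n+\alpha n\big[(1+\omega)g_{n+1}+\omega g_{n-1}-(1+2\omega)g_n\big].
\]

\subsection{The moments and the second resolvent function}

\begin{proposition}\label{moments}
For all $k,N\ge1$ and $\kappa>0$,
\begin{equation}\label{mk}
 m_k+N=N(N+\alpha)\sum_{n=1}^kc_{n,k}-\alpha N,
\end{equation}
where $c_{0,k}=\delta_{k,0}$, $c_{n,k}=0$ for $n>k$, and for $1\le n\le k$
\begin{multline}\label{crec}
 \big[\kappa(nN-k)+n^2\big]c_{n,k}\\
 =\big[\kappa(nN-k+1)-n^2\big]c_{n,k-1}+n^2(c_{n-1,k-1}+c_{n+1,k}).
\end{multline}
\end{proposition}

\begin{proof}
Write $g_n=\sum_kc_{n,k}z^k$. Then \eqref{crec} is the coefficient of $z^k$ in \eqref{LE2}, after
multiplication by $\kappa nN(1-z)$. Since $B_N(z_2)^{-1}=\overline{B_N(1/\bar z_2)}$, the number $c_{n,k}$ is
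the mean square modulus of the $k$-th Taylor coefficient of $B_N^n$. Different powers of $B_N$ are
uncorrelated, so \eqref{muhat} gives $\E|\int\zeta^{-k}d\mu|^2=\sum_nc_{n,k}$. By the second moments of the
Dirichlet law, the same quantity equals $(m_k+N+\alpha N)/(N(N+\alpha))$.
\end{proof}

Solved for increasing $k$ and decreasing $n$, the recursion determines every $m_k$ when $\kappa$ is
irrational, and hence for all $\kappa$ by continuity. For example, with $a=\kappa(N-1)$,
\[
 c_{1,1}=\frac1{a+1},\qquad c_{2,2}=\frac2{(a+1)(a+2)},\qquad c_{1,2}=\frac a{(a+2)(a+1-\kappa)} .
\]
These reproduce the partial fractions for $m_1$ and $m_2$ in \cite{WF}.

\begin{proposition}\label{W2}
Let $q_0(n)=\delta_{n,0}$, $q_{s+1}=\mathcal Rq_s$ and $G_s=\sum_{n=1}^sq_s(n)$. For every $K$, uniformly
for $N(1-|z|)\ge1$,
\[
 W_2(z)=-4\sum_{s<K}\frac{G_{s+2}+\alpha G_{s+1}}{N^s}+{\rm O}\big(N^{-K}(1-|z|)^{-K-2}\big).
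\]
\end{proposition}

\begin{proof}
By \eqref{mk}, $-W_2/4=N(N+\alpha)\sum_{n\ge1}g_n-\alpha N\omega$, and $G_1=\alpha\omega$. Iterating
\eqref{LE2} gives $g=\sum_{s<J}N^{-s}q_s+N^{-J}\mathcal R^Jg$. By Cauchy's estimates,
\[
 |(\mathcal R^Jg)_n(z)|\le\frac{Cn^J}{(1-|z|)^J}\max_{|n'-n|\le J}\ \sup_{|z'|\le(1+|z|)/2}|g_{n'}(z')| .
\]
Since $c_{n,k}\ge0$, the supremum is at most $g_{n'}(e^{-1/(2N)})=\E|B_N(e^{-1/(4N)})|^{2n'}$. By
\eqref{negmom} this decays faster than any power of $n'$. Now sum over $n$ with $J=K+2$.
\end{proof}

The first two coefficients are $-4\alpha z/(1-z)^2$ and $-4\alpha(1-\alpha)z(1+z)/(1-z)^3$, as in \cite{WF}.
By \eqref{rec}, the $q_s(n)$ are the entries with $n\ge0$ of the column $l=0$ of $Q$.

\subsection{The pair correlation in the bulk}
Write $\partial^2f(n)=f(n+1)-2f(n)+f(n-1)$. For $l\ge0$ define numbers $a_s(n)$ by $a_0(n)=\delta_{n,l}$ and
\begin{equation}\label{arec}
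 (n-l)\,a_{s+1}(n)=(s+2\alpha l^2)\,a_s(n)+\alpha n^2\,\partial^2a_s(n),\qquad n\in\Z .
\end{equation}
The case $n=l$ reads $s\,a_s(l)=-\alpha l^2(a_s(l-1)+a_s(l+1))$, which fixes $a_s(l)$ for $s\ge1$. Put
$r_{l,s}=\sum_na_s(n)$. Define also monic polynomials of degree $s$ by
$p_s(\kappa)=\sum_{n\ge1}\pi_s(n)/n$, where $\pi_0(n)=\delta_{n,1}$, $\pi_s(0)=0$ and
\[
 \pi_{s+1}(n)=\frac\kappa n\,\pi_s(n)+\frac n{s+1}\,\partial^2\pi_s(n),\qquad n\ge1 .
\]

\begin{corollary}\label{pair}
For every $\beta>0$, as $\lambda=2\pi x\to\infty$,
\begin{multline*}
 \rho^{\rm bulk}_{(2)}(x,0)\sim1-2\sum_{s\ge0}\frac{(-1)^s(2s+1)!\,p_{2s}(\kappa)}{\kappa^{2s+1}\lambda^{2s+2}}\\
 +2\sum_{l\ge1}\frac{d(l)^2}{\lambda^{4l^2/\beta}}\Re\Big[e^{\ii l\lambda}\sum_{s\ge0}r_{l,s}\Big(\frac\ii\lambda\Big)^s\Big].
\end{multline*}
Retaining the terms whose order exceeds $\lambda^{-K}$ leaves an error ${\rm O}(\lambda^{-K})$.
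\end{corollary}

\begin{proof}
By \eqref{rec}, the coefficient of $\omega^s$ in $(Q_s)_{nl}$ is $a_s(n)$. Hence
$R^{\rm bulk}_{l,s}=r_{l,s}(\ii/\lambda)^s$. The terms $l$ and $-l$ are complex conjugates, by the
uniqueness in Proposition \ref{formal}. For $l=0$, \eqref{arec} gives $a_s(-n)=(-1)^sa_s(n)$, and
$a_{s+1}(n)=s!\,\alpha^{s+1}\pi_s(n)$ for $n\ge0$. Dividing \eqref{arec} by $n$ and summing yields
$\sum_{n\ge1}a_{s+2}(n)=(s+1)!\,\alpha^{s+1}p_s(\kappa)$. Now apply Corollary \ref{bulk}.
\end{proof}

\begin{remark}
The last identity and Proposition \ref{W2} show that the coefficient of $N^{-s}$ in $m_k+N$ is a polynomial
in $k$ whose term of degree $s+1$ is $p_s(\kappa)(k/\kappa)^{s+1}$. So the $p_s$ continue to all orders the
structure function polynomials computed for $s\le9$ in \cite{FJM,WF}. The first few are
\[
 p_0=1,\quad p_1=\kappa-1,\quad p_2=(\kappa-1)^2,\quad p_3=(\kappa-1)\big(\kappa^2-\tfrac{11}6\kappa+1\big).
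\]
\end{remark}

\subsection{Comparison with \texorpdfstring{$\beta=1,2,4$}{beta = 1,2,4}}
For general $m$, \eqref{rec} and \eqref{diag} give
\begin{equation}\label{first}
 R^{\rm bulk}_{l,1}=\frac{\ii\alpha}\pi\sum_{i<j}\frac{(l_i-l_j)(1+\alpha l_il_j)}{x_i-x_j},
\end{equation}
and in particular $r_{l,1}=4\alpha l(1-\alpha l^2)$. For $\beta=4$ we have $d(1)^2=\pi/4$ and $d(2)^2=1/4$.
The three series in Corollary \ref{pair} then begin
\[
 1-\frac1{\lambda^2}+\frac3{2\lambda^4},\qquad
 \frac\pi2\Big(\frac{\cos\lambda}\lambda-\frac{\sin\lambda}{\lambda^2}\Big),\qquad
 \frac{\cos2\lambda}{2\lambda^4}+\frac{2\sin2\lambda}{\lambda^5}.
\]
This agrees with the classical formula $1-S(\lambda)^2+S'(\lambda)\int_0^\lambda S$, where
$S(\lambda)=\sin\lambda/\lambda$. For $\beta=1$ only the first harmonic occurs, and it begins
$8\lambda^{-4}\cos\lambda+64\lambda^{-5}\sin\lambda$, again as in the classical formula.

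For $\beta=2$ and $m=3$ put $\lambda_{ij}=2\pi(x_i-x_j)$. By \eqref{first}, the harmonic $l=(1,-1,0)$ begins
\[
 \frac{e^{\ii\lambda_{12}}}{\lambda_{12}^2}\Big(1+\frac{2\ii}{\lambda_{13}}-\frac{2\ii}{\lambda_{23}}\Big).
\]
This is the corresponding part of the $3\times3$ sine kernel determinant.

\section{A short survey of related work}\label{Survey}

Exact integral formulae for the bulk correlations are due to Forrester for even $\beta$
\cite[Ch.~13]{F10}, and to Ha \cite{Ha} and Okounkov \cite{Ok} for rational $\beta$. Moments of traces were
expressed as Jack polynomial sums by Jiang and Matsumoto \cite{JM}. Corrections in $1/N$ at a fixed
microscopic separation, a regime complementary to ours, are studied by Forrester and Shen \cite{FS}.

For arbitrary $\beta$, Qu and Valk\'o \cite{QV} represented $\rho^{\rm bulk}_{(2)}$ by a diffusion and a
tridiagonal differential system, and bounded its decay. Dumaz and Malvy \cite{DM} proved polynomial decay
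of locally averaged correlations of all orders. Assiotis \cite{As} obtained the leading term of
\eqref{haldane} by removing the first-order couplings from the system of \cite{QV}. He found $d(1)^2$, for
$\beta>2$, by analytic continuation from even $\beta$. Our change of variables $P$ is an analogue of that
correction for all orders, several points and finite $N$.

Li, Qu, Valk\'o and Vir\'ag \cite{LQVV} proved that $\rho^{\rm bulk}_{(2)}$ is holomorphic in $\beta$. Their
paper contains the bulk limit of \eqref{LE2}, and it expresses the pair correlation as a sum of phase
moments by means of spectral weights, as we do in \eqref{S2}. A first-order form of \eqref{gstep} for two
points appears in Feng, Tian and Wei \cite{FTW}.

Chhaibi, M\'eliot, Najnudel and Nikeghbali \cite{CMNN} prove leading-order Fisher--Hartwig asymptotics for
all $\beta$. They identify a holomorphic limit for small exponents through the conditional expectation
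identities for multiplicative chaos of \cite{CN,LN}. Proposition \ref{amplitude} follows the same plan, with
imaginary chaos and continuation in $\beta$. They also announce an unpublished companion manuscript on large
distance expansions for $\mathrm{Sine}_\beta$, including further Fourier corrections and connected three and
four point terms. We have not seen that manuscript.

Two of our algebraic inputs are classical. The bracket in Lemma \ref{inter} is the Ablowitz--Ladik bracket of
the Verblunsky coefficients, whose evaluation on Schur functions is known (see \cite{CS}). The identity
\eqref{berezin} is the recursion for the Berezin transform of the disc \cite{Ber}. We have not found the
closed system \eqref{LE} in the literature, nor its use to remove the resonances $z^l=z^n$ from the
recursion in $N$. Both rest on the independence of the Verblunsky coefficients. Unlike the hierarchy of
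\cite{WF}, they are therefore established here only for the ensemble without an external potential.

\end{document}
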